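\documentclass{amsproc}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\hull}[1]{\langle#1\rangle}
\newcommand{\bd}{\noindent {\sc Proof}.\ \ }
\newcommand{\AAA}{{\mathbb A}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\rot}{{\rm rot}}
\newcommand{\Cl}{{\rm Cl}}
\newcommand{\Int}{{\rm Int}}
\newcommand{\Fr}{{\rm Fr}}
\newcommand{\supp}{{\rm supp}}

\begin{document}

\title[Invariant continua of area contracting diffeomorphisms]
{Invariant continua of area contracting diffeomorphisms and rotation numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
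We show that an ergodic measure on an invariant continuum of an area
contracting $C^{1+\alpha}$ diffeomorphism of the plane is periodic, is
solenoidal, or charges a periodic indecomposable continuum, however weak the
contraction is. For an area contracting attractor-repellor map, an irrational
prime end rotation number therefore forces an indecomposable continuum through
the attractor. Under mild dissipation, we show that the prime end rotation
number of the attractor is rational.
\end{abstract}

\maketitle

\section{Introduction}

Let $h$ be an orientation preserving $C^{1+\alpha}$ diffeomorphism of $\R^2$.
We call $h$ {\em area contracting} if $\det Dh\leq b$ everywhere, for some
$b<1$. The H\'enon maps $(x,y)\mapsto(a-x^2-by,x)$ with $0<b<1$ are examples.
So are the period maps of damped oscillators $\ddot x+c\dot x+g(x,t)=0$,
when the solutions exist for all time.

A {\em continuum} is a nonempty compact connected set. It is {\em
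indecomposable} if it has more than one point and is not the union of two
proper subcontinua. It is {\em periodic} if some positive iterate of $h$ maps
it onto itself. A {\em cycle of period $k$} is a union of $k$ mutually
disjoint continua which $h$ permutes cyclically. All measures are Borel
probability measures.

\begin{definition}
An ergodic measure is {\em solenoidal} if there is a decreasing sequence of
cycles of full measure whose periods tend to infinity.
\end{definition}

A solenoidal measure has an infinite odometer as a factor. The model is the
limit of a period doubling cascade.

Extend $h$ to $S^2=\R^2\cup\{\infty\}$. Suppose that $\infty$ is a repellor
and that a point of the plane, denoted by $-\infty$, is an attracting fixed
point. Let $W_{\pm\infty}$ be their basins. Following Matsumoto \cite{M}, we
call $h$ a {\em nontrivial attractor-repellor map} if the two basins meet
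and do not cover $S^2$. Choose a lift $\tilde h$ of $h$ to the universal
cover of $\AAA=S^2\setminus\{\pm\infty\}$. Its action on the prime ends of
the basins defines two real numbers $\rot(\tilde h,\pm\infty)$.

For homeomorphisms these numbers are unrestricted. Irrational values appear
in \cite{HOR}, and every pair of values occurs by \cite{M}. For two equal
irrational values, the construction of \cite{M} can be made so that
$S^2\setminus W_\infty$ is a Cantor fan, the cone over a Denjoy minimal set.
The subject arose from periodic differential equations (\cite{OR}), and one
would like to know whether an area contracting diffeomorphism can produce
such a picture. This belongs to a wider problem, connected with a conjecture
of Tresser (see \cite{CPT}): which aperiodic motions can an area contracting
diffeomorphism have without being chaotic?

The known answers concern the following class, introduced by Crovisier and
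Pujals \cite{CP} under the name of strong dissipation. We use a version which
asks nothing of periodic orbits.

\begin{definition}\label{mild}
An area contracting diffeomorphism is {\em mildly dissipative} if, for every
nonatomic ergodic measure with compact support, both branches of the stable
manifold of almost every point are unbounded.
\end{definition}

The H\'enon maps with $b<1/4$ have this property (\cite{CP,CPT}). For mildly
dissipative maps of the disc, stable manifolds cut the disc and the dynamics
reduces to that of a map of a real tree. In this way Crovisier, Pujals and
Tresser \cite{CPT} showed that zero entropy leaves only periodic orbits and
odometers. In general a stable branch might stay inside the attractor, and
the reduction is not available. Our main result needs area contraction alone.

\begin{theorem}\label{main}
Let $h$ be area contracting, $\Lambda$ a continuum with $h(\Lambda)=\Lambda$,
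and $\mu$ an ergodic measure on $\Lambda$. Then one of the following holds.
\begin{enumerate}
\item $\mu$ is carried by a periodic orbit.
\item $\mu$ is solenoidal.
\item $\Lambda$ contains a periodic indecomposable continuum of positive
measure.
\end{enumerate}
\end{theorem}

The proof gives two further statements.

\begin{corollary}\label{cor}
Let $h$, $\Lambda$ and $\mu$ be as above.
\begin{enumerate}
\item If $\mu$ is nonatomic and ergodic for every iterate of $h$, then the
smallest subcontinuum of $\Lambda$ containing $\supp(\mu)$ is indecomposable.
\item If $\Lambda$ is arcwise connected, then $\mu$ is carried by a periodic
orbit.
\end{enumerate}
\end{corollary}

Part (1) applies to nonatomic weakly mixing measures and to measures
isomorphic to an irrational rotation. Part (2) applies to dendrites and fans.
Like Denjoy's theorem, these statements have no purely topological reason,
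since the end points of a Cantor fan can carry any Cantor dynamics. The bound
on $\det Dh$ is used only on the forward orbit of a disc around $\Lambda$.
So they also hold for the attractor of an area contracting embedding of a
closed disc into its interior. Sections 2, 3 and 4 contain the proofs.

\medskip
We return to prime ends. The next theorem, proved in Section 5, excludes the
Cantor fan above and every other attractor without indecomposable subcontinua.

\begin{theorem}\label{main2}
Let $h$ be an area contracting nontrivial attractor-repellor map. If
$\rot(\tilde h,\infty)$ or $\rot(\tilde h,-\infty)$ is irrational, then
$S^2\setminus W_\infty$ contains a periodic indecomposable continuum passing
through $-\infty$.
\end{theorem}

\medskip
Under mild dissipation the rotation number of the attractor is never
irrational, even in the presence of chaos. Here $\infty$ need not be a
repellor. The proof is in Section 6.

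\begin{theorem}\label{main3}
Let $h$ be mildly dissipative, and let $-\infty$ be an attracting fixed point
with basin $W$. Suppose that a closed disc $D\subset\R^2$ satisfies
$$-\infty\in\Int(D),\qquad D\not\subset W,\qquad h(D\cap W)\subset D.$$
Then $\rot(\tilde h,-\infty)$ is rational, and $\Fr(W)$ contains a periodic
point with this rotation number.
\end{theorem}

Such a disc exists for every nontrivial attractor-repellor map. For a H\'enon
map a large square will do, because a point which leaves it escapes to
infinity. Thus for $0<b<1/4$ the basin of every attracting fixed point of a
H\'enon map has a rational rotation number. Alligood and Yorke \cite{AY}
described the accessible points of a basin boundary in the rational case.
Theorem \ref{main3} says that for these maps there is no other case.

We have not been able to remove mild dissipation from Theorem \ref{main3}.
Nor does Theorem \ref{main} settle the zero entropy problem, since an
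indecomposable continuum need not carry entropy.

The use of stable manifolds as cross cuts is due to \cite{CP}. What replaces
mild dissipation here is an area estimate, which completes a local stable arc
to a separating curve by adding two exponentially short segments. The way we
locate principal point sets in Section 5 comes from Section 4 of \cite{M}.

\section{The mass of a set}

\noindent{\bf 2.1.}
In Sections 2, 3 and 4, $h$ is area contracting and $\Lambda$ is an invariant
continuum. Fix a closed disc $D$ containing $\Lambda$ in its interior, and put
$K=\bigcap_{n\geq0}h^n(D)$. Then $\Lambda\subset K$. Since
\begin{equation}\label{area}
{\rm area}(h^n(D))\leq b^n\,{\rm area}(D),
\end{equation}
the set $K$ has empty interior.

\begin{lemma}\label{tree}
No compact subset of $K$ separates the plane. The intersection of two
continua in $K$ is empty or connected.
\end{lemma}

\bd A bounded complementary component of a compact subset of $K$ has its
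frontier in each disc $h^n(D)$. It is therefore contained in each of these
discs, hence in $K$, which is impossible. The second assertion follows from
Janiszewski's theorem that two plane continua with disconnected intersection
have a union which separates the plane (\cite{Ku}). \qed

\medskip
By compactness, any family of subcontinua of $\Lambda$ with a common point
has connected intersection. So each nonempty set $E\subset\Lambda$ lies in a
smallest subcontinuum $\hull{E}$ of $\Lambda$, and $h(\hull{E})=\hull{h(E)}$.
We write $[x,y]$ for $\hull{\{x,y\}}$. This continuum need not be an arc.

\medskip
\noindent{\bf 2.2.}
Until the end of {\bf 4.1}, fix a fixed point $p\in\Lambda$ and a nonatomic
ergodic measure $\mu$ on $\Lambda$. Define the {\em mass} of a
$\sigma$-compact set $E\subset\R^2$ by
$$M(E)=\mu(\{x\in\Lambda\mid [p,x]\cap E\neq\emptyset\}).$$
The set on the right is Borel. Indeed, for compact $E$ its complement is the
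union over $j\geq1$ of the closed sets of those $x$ which can be joined to
$p$ by a subcontinuum of $\Lambda$ staying at distance at least $1/j$ from
$E$. For the same reason $\{(x,y)\mid y\in[p,x]\}$ is Borel.

The mass is monotone and subadditive, and
$$M(E)\geq\mu(E),\qquad M(h(E))=M(E).$$
If compact sets $E_j$ decrease to $E$, then $M(E_j)\to M(E)$, because each
$[p,x]$ is compact.

\begin{lemma}\label{cross}
Let $\ell$ be a closed path made of an arc $\Gamma$ avoiding $p$ and a path
avoiding $\Lambda$. Let $S^+$ and $S^-$ be connected $\sigma$-compact sets,
disjoint from $\ell$, around which $\ell$ has different winding numbers. Then
$$M(\Gamma)\geq\min\{M(S^+),M(S^-)\}.$$
\end{lemma}

\bd Around one of the two sets, say $S$, the winding number differs from the
winding number around $p$. A continuum $[p,x]$ which meets $S$ must meet
$\ell$. As it lies in $\Lambda$, it meets $\Gamma$. \qed

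\section{A stable arc of positive mass}

\noindent{\bf 3.1.}
Let $\lambda^-\leq\lambda^+$ be the Lyapunov exponents of $\mu$. Their sum is
at most $\log b$. An ergodic measure with two negative exponents is carried
by an attracting periodic orbit. Hence
$$\lambda^-\leq\log b<0\leq\lambda^+.$$
Let $W^s(x)$ be the set of points $y$ such that $d(h^n(x),h^n(y))\to0$
exponentially as $n\to\infty$. For almost every $x$ it is an injectively
immersed line. Define $W^u(x)$ likewise, using $h^{-1}$.

\begin{lemma}\label{null}
Each of the sets $W^s(x)$ and $W^u(x)$ has measure zero.
\end{lemma}

\bd If $W^s(x)$ has positive measure, then $h^k(W^s(x))$ meets it for some
$k\geq1$, and the two sets coincide. Thus $d(h^{n+k}(y),h^n(y))\to0$ for
$y\in W^s(x)$, and every recurrent point of $W^s(x)$ is periodic. So $\mu$ is
atomic, a contradiction. The same argument applies to $h^{-1}$. \qed

\medskip
We recall the Lyapunov charts of Pesin theory (\cite{BP,KM}). Fix
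$\varepsilon>0$ small, in particular with $100\varepsilon<\abs{\log b}$.
Almost every $x$ has an affine chart centered at $x$, and in it a square
$Q(x)$ of radius $r(x)$. These depend measurably on $x$, and
$r(h^{\pm1}(x))\geq e^{-\varepsilon}r(x)$. Read in the charts at $x$ and
$h(x)$, the restriction of $h$ to $Q(x)$ is the sum of an
$\varepsilon$-Lipschitz map and a diagonal linear map. The entries of the
latter are, in absolute value, within a factor $e^\varepsilon$ of
$e^{\lambda^-}$ and $e^{\lambda^+}$.

The {\em local stable manifold} of $x$ consists of the points $y$ such that
$h^n(y)$ lies in $Q(h^n(x))$ for all $n\geq0$ and has norm
$O(e^{n\lambda^-/2})$ in the chart. It is a graph of small slope over the
first axis. If $\lambda^+>0$, there is also a local unstable manifold, a
graph over the second axis.

By Lusin's theorem there is a compact set of positive measure on which all
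these objects are continuous. We may assume that each of its points has
$\omega$-limit set $\supp(\mu)$. Choose a point $z\neq p$ in the support of
the restriction of $\mu$ to this set. Let $R\subset\Int(D)\setminus\{p\}$ be
a small square centered at $z$ in the chart at $z$, with affine coordinates
$(s,t)$ scaled so that $R=[-1,1]^2$. Let $B$ be the part of our compact set in
a much smaller closed neighbourhood of $z$. Then $\mu(B)>0$, and the
following standard properties hold.

\smallskip
(a) $B\subset[-1/4,1/4]^2$. For $x\in B$, the local stable manifold meets $R$
in the graph $W(x)$ of a continuous function $\varphi_x:[-1,1]\to[-1/2,1/2]$,
which depends continuously on $x$. Two such graphs are equal or disjoint, and
${\rm diam}(h^n(W(x)))\to0$.

(b) If $\lambda^+>0$, the local unstable manifold of $x\in B$ meets $R$ in a
graph $W'(x)$ over the $t$-axis, whose backward iterates stay in $D$. Thus
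$W'(x)\subset K$. Two such graphs are equal or disjoint, and each meets each
$W(x')$ in exactly one point.

\smallskip
For $x\in B$ and $0<\delta\leq1/2$, define a strip and its two halves by
\begin{align*}
T(x,\delta)&=\{(s,t)\in R\mid\abs{t-\varphi_x(s)}\leq\delta\},\\
T^\pm(x,\delta)&=\{(s,t)\in R\mid 0<\pm(t-\varphi_x(s))\leq\delta\}.
\end{align*}

\begin{lemma}\label{strip}
Assume $\lambda^+=0$. There is $c\in(0,1/2)$ such that the following holds
for all large $n$. If $x$ and $y=h^n(x)$ belong to $B$ and
$\delta\leq ce^{-4\varepsilon n}$, then
$$h^n(T(x,\delta))\subset R\cap\{\abs{s}<1/2\},\qquad
h^n(T(x,\delta))\cap W(y)=h^n(W(x)).$$
\end{lemma}

\bd Since $\lambda^+=0$, the map $h$ is $e^{2\varepsilon}$-Lipschitz in the
charts. Let $u\in T(x,\delta)$, and let $u'\in W(x)$ have the same coordinate
$s$. The point $h^j(u')$ has norm at most $\frac12r(x)e^{j\lambda^-/2}$ in
the chart at $h^j(x)$. As long as the orbit of $u$ has stayed in the squares,
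the distance from $h^j(u)$ to $h^j(u')$ in that chart is at most a constant
times $\delta e^{2\varepsilon j}$. The square $Q(h^j(x))$ has radius at least
$r(x)e^{-\varepsilon j}$. So for small $c$, the orbit of $u$ stays in the
squares up to time $n$, and $h^n(u)$ is within $O(e^{-2\varepsilon n})$ of
$y$. The constants are uniform because $x,y\in B$. This proves the first
inclusion.

If $h^n(u)\in W(y)$, then the orbit of $u$ stays in the squares forever and
converges at the required rate. Thus $u$ is in the local stable manifold of
$x$, that is, $u\in W(x)$. Conversely $h^n(W(x))$ lies in $R$ and in the
local stable manifold of $y$, hence in $W(y)$. \qed

\medskip
Call $x\in B$ {\em two-sided} if, in every neighbourhood of $x$, the part
above $W(x)$ and the part below $W(x)$ both have positive measure.

\begin{lemma}\label{sides}
Almost every point of $B$ is two-sided.
\end{lemma}

\bd Let $O$ be a member of a countable basis of the plane, and let $\nu$ be
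the image of $\mu\vert_{O\cap B}$ under $x\mapsto\varphi_x(0)$. By (a) and
Lemma \ref{null}, $\nu$ has no atoms. So for $\nu$-almost every number $v$,
both $(-\infty,v)$ and $(v,\infty)$ have positive $\nu$-measure. The graphs
are ordered by their values at $0$. Hence for almost every $x\in O\cap B$,
the parts of $O\cap B$ above and below $W(x)$ have positive measure. Now let
$O$ vary. \qed

\medskip
\noindent{\bf 3.2.}
The following proposition is the main step.

\begin{proposition}\label{key}
There is $x\in B$ such that $M(W(x))>0$.
\end{proposition}

Suppose on the contrary that
\begin{equation}\label{zero}
M(W(x))=0\quad\mbox{for all }x\in B.
\end{equation}
We distinguish two cases.

\medskip
\noindent{\sc Case 1.} $\lambda^+>0$.

A point $x\in B$ divides $W(x)$ into a left half and a right half. We claim
that for almost every $x$, neither half is contained in $\Lambda$. Let $E$ be
the closed set of points of $B$ whose right half lies in $\Lambda$, and
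suppose $\mu(E)>0$. The graphs $W'(x)$ are ordered from left to right, and
each has measure zero. So there are $x_3,x_4\in E$ with
$W'(x_3)\neq W'(x_4)$, such that the part of $E$ to the left of both graphs
has positive measure. In that part choose $x_1,x_2$ with $W(x_1)\neq W(x_2)$.
The right halves of $W(x_1)$ and $W(x_2)$ cross $W'(x_3)$ and $W'(x_4)$.
These four arcs contain a Jordan curve, which lies in $K$. This contradicts
Lemma \ref{tree}. The left halves are treated in the same way.

Choose a two-sided point $x$ such that each half of $W(x)$ has a point outside
$\Lambda$. Let $\Gamma$ be the subarc of $W(x)$ between two such points. By
Lemma \ref{tree} we can close $\Gamma$ up by a path avoiding $\Lambda$. For
small $\eta$, the sets
$$S^\pm=T^\pm(x,\eta)\cap\{\abs{s-s(x)}<\eta\}$$
miss the closed path, and their winding numbers differ by one. Both have
positive measure. Lemma \ref{cross} gives $M(\Gamma)>0$, contrary to
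(\ref{zero}).

\medskip
\noindent{\sc Case 2.} $\lambda^+=0$.

By (\ref{zero}), $M(T(x,\eta))\to0$ as $\eta\to0$ for each $x\in B$. If
$x_j\to x$ and $\delta_j\to0$, then $T(x_j,\delta_j)\subset T(x,\eta)$ for
large $j$. Since $B$ is compact, it follows that
\begin{equation}\label{small}
\sup_{x\in B}M(T(x,\delta))\to0\quad\mbox{as }\delta\to0.
\end{equation}
Put
$$m(x,\delta)=\min\{M(T^+(x,\delta)),\,M(T^-(x,\delta))\}.$$
This is positive if $x$ is two-sided. The next lemma transfers it from a strip
to a much thinner one.

\begin{lemma}\label{transfer}
There is $C>0$ such that the following holds for all large $n$. If $x$ and
$y=h^n(x)$ belong to $B$ and $\delta\leq ce^{-4\varepsilon n}$, then
$$m(y,Cb^n)\geq m(x,\delta).$$
\end{lemma}

\bd Write $\delta'=Cb^n$. The parts of $T^+(y,\delta')$ in $\{s\leq-1/2\}$
and in $\{s\geq1/2\}$ have area equal to a fixed multiple of $\delta'$. By
(\ref{area}) we can choose $C$, independently of $n$ and $y$, so that neither
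part is contained in $h^n(D)$. Take points $u$ and $v$ outside $h^n(D)$, one
in each part.

Let $\Gamma$ be the arc which goes vertically from $u$ down to $W(y)$, follows
$W(y)$, and goes vertically up to $v$. It lies in $T^+(y,\delta')\cup W(y)$.
By (\ref{zero}),
$$M(\Gamma)\leq M(T^+(y,\delta')).$$
Join $v$ to $u$ by a path outside the disc $h^n(D)$. This path avoids
$\Lambda$, and together with $\Gamma$ it forms a closed path $\ell$.

Consider the connected sets $S^\pm=h^n(T^\pm(x,\delta))$. They lie in
$h^n(D)$, because $R\subset D$, so they miss the added path. By Lemma
\ref{strip} they miss the two vertical segments and $W(y)$. Thus they are
disjoint from $\ell$.

The set $h^n(T(x,\delta))$ is a neighbourhood of $y$. The path $\ell$ passes
through it exactly once, along $W(y)$, and the rest of this neighbourhood is
$S^+\cup S^-$. Points just above and just below $y$ have different winding
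numbers. Hence so do $S^+$ and $S^-$. Lemma \ref{cross} and the invariance of
$M$ give
$$M(T^+(y,\delta'))\geq\min\{M(S^+),M(S^-)\}=m(x,\delta).$$
Choosing $u$ and $v$ in $T^-(y,\delta')$ gives the same bound for the lower
half. \qed

\medskip
Choose $x\in B$ whose orbit returns to $B$ with a positive asymptotic
frequency, and only at two-sided points. Then every interval $[2t,3t]$ with
$t$ large contains a return time. Starting from a large return time $t_0$,
choose return times $t_k$ with $2t_k\leq t_{k+1}\leq3t_k$. The differences
$n_k=t_{k+1}-t_k$ satisfy
$$n_k\geq t_k,\qquad n_{k+1}\leq2t_{k+1}\leq6n_k.$$
Set $\delta_0=ce^{-4\varepsilon n_0}$ and $\delta_{k+1}=Cb^{n_k}$. Since
$be^{24\varepsilon}<1$ and $t_0$ is large,
$$\delta_{k+1}\leq ce^{-24\varepsilon n_k}\leq ce^{-4\varepsilon n_{k+1}}.$$
So Lemma \ref{transfer} applies at every step, and
$$m(h^{t_k}(x),\delta_k)\geq m(h^{t_0}(x),\delta_0)>0\quad\mbox{for all }k.$$
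As $\delta_k\to0$, this contradicts (\ref{small}). Proposition \ref{key} is
proved.

\section{Decomposition of an ergodic measure}

\noindent{\bf 4.1.}
We deduce that, outside a null set, there are only finitely many continua
$[p,x]$.

\begin{proposition}\label{finite}
There are $k\geq1$ and a Borel set $E$ with the following properties.
\begin{enumerate}
\item Up to null sets, $h^k(E)=E$ and $E,h(E),\ldots,h^{k-1}(E)$ form a
partition of $\Lambda$.
\item If $\Sigma=\supp(\mu\vert_E)$, then $[p,x]=\hull{\Sigma\cup\{p\}}$ for
almost every $x\in E$.
\end{enumerate}
\end{proposition}

\bd Take $x_0\in B$ with $m_0=M(W(x_0))>0$. The arcs $h^n(W(x_0))$ all have
mass $m_0$, and their diameters tend to zero. Since
$\omega(x_0)=\supp(\mu)$, every closed ball centered at a point
$y\in\supp(\mu)$ contains one of them. Hence $M(\{y\})\geq m_0$. By Fubini's
theorem,
$$\int\mu([p,x])\,d\mu(x)=\int M(\{y\})\,d\mu(y)\geq m_0.$$
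The function $x\mapsto\mu([p,x])$ is invariant. So it equals a positive
constant on an invariant set $G$ of full measure.

If $x\in G$ and $y\in G\cap[p,x]$, then $[p,y]\subset[p,x]$, and the two sets
have the same measure. They therefore agree up to a null set. It follows
that for $x,x'\in G$, the sets $[p,x]$ and $[p,x']$ are either equal or
disjoint, up to null sets. So there are finitely many classes of such sets,
and $h$ permutes them. By ergodicity the permutation is cyclic and the classes
cover almost all of $\Lambda$. Let $E$ be one of these sets. This gives (1).

For almost every $x\in E$, the closed set $[p,x]$ contains almost all of $E$,
so it contains $\Sigma$. Also almost every $x\in E$ belongs to $\Sigma$. These
two facts give (2). \qed

\begin{proposition}\label{dich}
The continuum $L=\hull{\Sigma}$ satisfies $h^k(L)=L$, and the union of its
iterates has full measure. If $p\in L$, then $L$ is indecomposable.
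\end{proposition}

\bd The first assertions follow from Proposition \ref{finite} (1). Assume
$p\in L$. Then $[p,x]=L$ for almost every $x\in E$. Suppose $L=L_1\cup L_2$,
where $L_1$ and $L_2$ are continua and $p\in L_1\neq L$. Almost no point of
$E$ is in $L_1$, since $x\in L_1$ implies $[p,x]\subset L_1$. So the closed
set $L_2$ contains $\Sigma$, and $L_2=L$. Finally $L$ is not a point, because
$\mu$ is nonatomic. \qed

\medskip
\noindent{\bf 4.2.}
Let us prove Theorem \ref{main}. Assume that neither (1) nor (3) holds. Then
$\mu$ is nonatomic. The continuum $\Lambda_0=\hull{\supp(\mu)}$ is invariant
and does not separate the plane. By the theorem of Cartwright and Littlewood
\cite{CL}, it contains a fixed point $p$.

Apply Proposition \ref{dich} with this $p$. Since (3) fails, $p\notin L$. The
union $X$ of the iterates of $L$ is a compact subset of $\Lambda_0$ which
contains $\supp(\mu)$ but not $p$. By the minimality of $\Lambda_0$, it is not
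connected. Its components therefore form a cycle of some period $d\geq2$.

Let $\Lambda_1$ be a component of $X$, and $\mu_1$ the normalized restriction
of $\mu$ to $\Lambda_1$. Then $\mu_1$ is nonatomic and ergodic for the area
contracting map $h^d$, and (3) fails for $\mu_1$ as well. So the argument can
be repeated indefinitely. We obtain a decreasing sequence of cycles of full
measure, and the period at least doubles at each step. Thus $\mu$ is
solenoidal, and Theorem \ref{main} is proved.

\medskip
\noindent{\sc Proof of Corollary \ref{cor}}.
For (1), take a fixed point $p\in\hull{\supp(\mu)}$ as above. The set $E$ of
Proposition \ref{finite} is invariant by $h^k$ and has measure $1/k$, so
$k=1$. Thus $L=\hull{\supp(\mu)}$ contains $p$, and it is indecomposable by
Proposition \ref{dich}.

For (2), suppose that $\mu$ is nonatomic, and take a fixed point
$p\in\Lambda$. For $x\neq p$, the continuum $[p,x]$ is an arc with end points
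$p$ and $x$, so it determines $x$. Then Proposition \ref{finite} (2) shows
that $\mu\vert_E$ is concentrated at one point, a contradiction. \qed

\section{Realization of a prime end rotation number}

\noindent{\bf 5.1.}
In this paragraph $h$ is only an orientation preserving homeomorphism of
$S^2$ which fixes $\pm\infty$, and $-\infty$ is an attractor with basin $W$.
Let $\pi:\tilde\AAA\to\AAA$ be the universal covering and $\tau$ the
generator of the deck group. Let $\Pi_1:\tilde\AAA\to\R$ be the angular
coordinate, so that $\Pi_1\circ\tau=\Pi_1+1$. The rotation number of an
invariant measure with compact support in $\AAA$ is the integral of
$\Pi_1\circ\tilde h-\Pi_1$.

Let $W^*$ be the prime end compactification of $W$, and $h^*$ the induced
homeomorphism. Recall that a prime end $\xi$ is represented by nested
sequences of cross cuts whose diameters tend to zero. The limit points of
such sequences form the {\em principal set} $P(\xi)\subset\Fr(W)$, and
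$h(P(\xi))=P(h^*(\xi))$. Take a conformal map from the unit disc onto $W$
sending $0$ to $-\infty$, and let $\rho_\xi:[0,1)\to W$ be the image of the
radius ending at $\xi$. By Lindel\"of's theorem the limit set of $\rho_\xi$ is
$P(\xi)$ (see \cite{P}). We use the conformal angle to identify the universal
cover of $\partial W^*$ with $\R$, in such a way that $\tau$ acts by adding
$1$.

\begin{proposition}\label{real}
Let $D\subset S^2\setminus\{\infty\}$ be a closed disc such that
$$-\infty\in\Int(D),\quad D\not\subset W,\quad W\not\subset D,\quad
h(D\cap W)\subset D.$$
Let $V$ be the component of $W\cap\Int(D)$ containing $-\infty$. Then there is
a nonempty compact invariant set $Y\subset\Cl(V)\cap\Fr(W)$ on which every
invariant measure has rotation number $\rot(\tilde h,-\infty)$.
\end{proposition}

\bd The set $h(V)$ is open, connected, contained in $D\cap W$, and contains
$-\infty$. So $h(V)\subset V$. If $V$ were relatively compact in $W$, it would
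be open and closed in $\Int(D)$, and we would get $D\subset W$. Hence the
closure of $V$ in $W^*$ meets $\partial W^*$ in a nonempty closed set, which
is forward invariant. Choose in it a minimal set $\Xi$ of $h^*$.

Let $\xi\in\Xi$. The connected set $V$ contains $-\infty$ and meets every
neighbourhood of $\xi$. So it meets every cross cut which separates $\xi$ from
$-\infty$, and therefore $P(\xi)\subset\Cl(V)$. Put
$$Y=\Cl\Big(\bigcup_{\xi\in\Xi}P(\xi)\Big).$$
This is a compact invariant subset of $\Cl(V)\cap\Fr(W)$.

The open set $W\cup(S^2\setminus D)$ is connected and disjoint from $Y$. It
contains an arc from $-\infty$ to $\infty$, whose complement is an open disc
in $\AAA$. Let $N$ be a compact neighbourhood of $Y$ in this disc. Then
$\pi^{-1}(N)$ is the disjoint union of the translates $\tau^i(\tilde N)$ of a
compact set $\tilde N$.

For $\xi\in\Xi$, the ray $\rho_\xi$ is eventually in $N$. A lift $\tilde\xi$
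of $\xi$ determines a lift $\tilde\rho_{\tilde\xi}$ of the ray, which is
eventually in a single translate of $\tilde N$. Its limit set
$\tilde P(\tilde\xi)$ is the lift of $P(\xi)$ lying in that translate. We have
\begin{equation}\label{equiv}
\tilde h(\tilde P(\tilde\xi))=\tilde P(\tilde h^*(\tilde\xi)).
\end{equation}
Indeed the paths $\tilde h\circ\tilde\rho_{\tilde\xi}$ and
$\tilde\rho_{\tilde h^*(\tilde\xi)}$ both project to paths with limit set
$P(h^*(\xi))$, so each is eventually in one translate of $\tilde N$. They
converge to the same lifted prime end, so they cross the same lifts of small
cross cuts contained in $N$. Hence the two translates are the same.

The closed sets
$$\Xi_j=\{\xi\in\Xi\mid\rho_\xi([1-1/j,1))\subset N\},\qquad j\geq2,$$
cover $\Xi$. By Baire's theorem some $\Xi_j$ has nonempty interior in $\Xi$.
The quantity $\Pi_1(\tilde\rho_{\tilde\xi}(1-1/j))-\tilde\xi$ is a continuous
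periodic function of $\tilde\xi$, and $\tilde N$ is compact. So there is $C$
such that
\begin{equation}\label{bound}
\abs{\Pi_1(\tilde x)-\tilde\xi}\leq C\quad\mbox{for }\tilde x\in\tilde P(\tilde\xi),
\end{equation}
whenever $\xi\in\Xi_j$. By minimality every orbit in $\Xi$ enters $\Xi_j$
within a bounded time. In view of (\ref{equiv}), the estimate (\ref{bound})
holds for all $\xi\in\Xi$, with a larger $C$.

Write $\beta=\rot(\tilde h,-\infty)$. For the circle homeomorphism we have
$\abs{(\tilde h^*)^n(\tilde\xi)-\tilde\xi-n\beta}\leq1$. Together with
(\ref{equiv}) and (\ref{bound}), this gives
$$\abs{\Pi_1(\tilde h^n(\tilde x))-\Pi_1(\tilde x)-n\beta}\leq2C+1$$
for all $n$ and all $\tilde x\in\tilde P(\tilde\xi)$. By continuity the
inequality holds on $\pi^{-1}(Y)$, and the proposition follows. \qed

\medskip
\noindent{\bf 5.2.}
We prove Theorem \ref{main2}. The set $\Lambda=S^2\setminus W_\infty$ is an
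invariant continuum in the plane, and it contains the fixed point
$p=-\infty$.

Proposition \ref{real} applies to $h$ and $W_{-\infty}$, with $D$ the
complement of a repelling open disc around $\infty$. Indeed $D$ contains the
points which lie in neither basin, so $D\not\subset W_{-\infty}$. A point in
both basins has a backward iterate outside $D$, so $W_{-\infty}\not\subset D$.
By symmetry the proposition also applies to $h^{-1}$ and $W_\infty$.

So if one of the two prime end rotation numbers is irrational, there is an
ergodic measure $\mu$ with compact support in $\AAA$ and with irrational
rotation number. Its support is bounded and invariant, hence contained in
$\Lambda$. It is nonatomic, because a periodic orbit has a rational rotation
number.

Let $L$ and $k$ be given by Proposition \ref{dich}, and suppose $p\notin L$.
By Lemma \ref{tree}, an arc from $p$ to $\infty$ avoids $L$. So $L$ lies in
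an open disc in $\AAA$ and lifts to a continuum $\tilde L$. Then
$\tilde h^k(\tilde L)=\tau^i(\tilde L)$ for some $i\in\Z$, and $\mu$ has
rotation number $i/k$. This is a contradiction. Hence $p\in L$, and $L$ is
indecomposable. The proof of Theorem \ref{main2} is complete.

\section{Mildly dissipative case}

We prove Theorem \ref{main3}. The basin $W$ is open and invariant, so it has
infinite area, and $W\not\subset D$. Let $V$ and $Y$ be given by Proposition
\ref{real}. It is enough to show that every ergodic measure on $Y$ is atomic.
For then $Y\subset\Fr(W)$ contains a periodic orbit, whose rotation number is
$\rot(\tilde h,-\infty)$.

Suppose that $\mu$ is a nonatomic ergodic measure on $Y$. Let $\Delta$ be a
bounded open round disc containing $D$. For almost every $x$, both branches of
$W^s(x)$ leave $\Delta$. Let $\gamma(x)$ be the open arc of $W^s(x)$ through
$x$ which ends at the first exit of each branch. It is a cross cut of
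$\Delta$, and two such cross cuts are equal or disjoint. Each of them meets
$\Cl(V)$. Each of them misses $W$, since the forward orbits of its points
approach $Y$.

Thus $V$ lies in one component of $\Delta\setminus\gamma$, for each such cross
cut $\gamma$. Denote the other component by $O(\gamma)$. It is a nonempty open
set disjoint from $\Cl(V)$. We claim that
$$O(\gamma)\cap O(\gamma')=\emptyset\quad\mbox{if }\gamma\neq\gamma'.$$
Since $\gamma'$ misses $\gamma$ and meets $\Cl(V)$, it misses $O(\gamma)$. So
the connected set $O(\gamma)\cup\gamma$ lies in one component of
$\Delta\setminus\gamma'$. It meets $\Cl(V)$, so this component is not
$O(\gamma')$. This proves the claim.

Consequently there are only countably many cross cuts $\gamma(x)$, and $\mu$
is carried by countably many stable manifolds. This contradicts Lemma
\ref{null}, whose proof applies to any nonatomic ergodic measure with compact
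support. Theorem \ref{main3} is proved.

\end{document}
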